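\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\st}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title[Bubbling for the Willmore flow]{Bubble decomposition for the Willmore flow\\ along every sequence of times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Willmore flow of closed surfaces in $\R^n$, of any genus and energy, near its finite or infinite maximal time. We show that every sequence of times has a subsequence along which all of the energy is carried by a weak limit and by Willmore bubbles. Nothing is assumed about the gradient of the energy at these times or about the conformal class. The bubbles are finite in number for spheres and tori, and at most countable in general. The method also gives a compactness theorem for the final time slices of flows that dissipate little energy.
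\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}

Let $\Sigma$ be a closed, connected, oriented surface and let $n\ge3$. For an immersion $F:\Sigma\to\R^n$ with area measure $\sigma$, second fundamental form $A$, tracefree part $A^\circ$ and mean curvature vector $H=\operatorname{tr}A$, set
\[
W(F):=\frac14\int|H|^2\,d\sigma,\qquad E(F):=\int|A|^2\,d\sigma=4W(F)-4\pi\chi(\Sigma).
\]
The Willmore flow is the $L^2$ gradient flow of $\frac12E$,
\begin{equation}\label{eq:flow}
\partial_tf=-\cT(f),\qquad \cT(f):=\Delta^\perp H+\la H,A^\circ_{ij}\ra A^\circ_{ij}.
\end{equation}
Each smooth immersion $f(0)$ gives a unique smooth solution on a maximal interval $[0,T_+)$, with
\begin{equation}\label{eq:diss}
E(f(t_2))+2\int_{t_1}^{t_2}\|\cT(f(t))\|_{L^2}^2\,dt=E(f(t_1)).
\end{equation}
The scaling $f\mapsto\lambda f(\lambda^{-4}t)$ preserves both the equation and the energy.

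Kuwert and Sch\"atzle \cite{KS1,KS2} showed that the flow breaks down only through concentration of curvature. By rescaling at the smallest scale of concentration, along selected times, they obtained a complete Willmore surface. Such blow-ups are studied further in \cite{KS3,CFS,LN} and, with boundary, in \cite{BS}; singularities do occur \cite{Bl}. These constructions produce one bubble and do not account for all of the concentrating energy. Energy quantization for the flow is a goal of the program in \cite{PR}, and is posed by Lan, Martino and Rivi\`ere as \cite[Open Question II.16]{LMR}.

\subsection{Statement of the results}

We prove quantization along \emph{arbitrary} sequences of times. Since necks may pinch, a bubble can consist of several sheets attached at points.

\begin{defn}[Bubble]\label{def:bubble}
A \emph{bubble} $V=(F,Z)$ is a finite set $Z\subset\R^n$ and a smooth proper immersion $F:M\to\R^n\setminus Z$ of a surface, possibly disconnected or empty, such that:
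\begin{enumerate}
\item $\cT(F)=0$, $E(F)<\infty$, and the area ratios $r^{-2}\sigma(F^{-1}(B_r(x)))$ are bounded;
\item $F$ is \emph{balanced}: $\frac{d}{d\eps}\big|_{\eps=0}E(F+\eps Y\circ F)=0$ for all $Y\in C_c^\infty(\R^n;\R^n)$.
\end{enumerate}
We write $E(V)=E(F)$, $W(V)=W(F)$, and call $V$ \emph{flat} if $E(V)=0$.
\end{defn}

\begin{defn}[Family of bubbles]
A \emph{frame} is a sequence $(x_k,\lambda_k)$ in $\R^n\times(0,\infty)$. Two frames are \emph{orthogonal} if
\[
\frac{\lambda_k}{\lambda_k'}+\frac{\lambda'_k}{\lambda_k}+\frac{|x_k-x_k'|}{\lambda_k}\to\infty .
\]
A sequence of immersions $F_k$ \emph{carries the family} $(V_j)_{j\in J}$ if $J$ is at most countable, the $V_j$ are non-flat bubbles, and there are pairwise orthogonal frames $(x_{j,k},\lambda_{j,k})$ such that $\lambda_{j,k}^{-1}(F_k-x_{j,k})\to V_j$ as varifolds.
\end{defn}

\begin{mainthm}[Bubbling along every sequence of times]\label{thm:1}
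Let $f$ be a maximal solution of \eqref{eq:flow} and let $t_k\to T_+$ be any sequence.

\emph{(Finite time blow-up)} If $T_+<\infty$, the area measures of $f(t)$ converge, as $t\to T_+$, to that of a $W^{2,2}$ branched conformal immersion $f_*$ of a closed surface, possibly disconnected or empty. A subsequence of $f(t_k)$ carries a family $(V_j)$ with $\lambda_{j,k}\ll(T_+-t_k)^{1/4}$ and
\[
\lim_{t\to T_+}E(f(t))=E(f_*)+\sum_jE(V_j),\qquad \lim_{t\to T_+}W(f(t))=W(f_*)+\sum_jW(V_j).
\]

\emph{(Global solution)} If $T_+=\infty$, a subsequence of $f(t_k)$ carries a family $(V_j)$ with $\lambda_{j,k}\ll t_k^{1/4}$ and
\[
\lim_{t\to\infty}E(f(t))=\sum_jE(V_j),\qquad \lim_{t\to\infty}W(f(t))=\sum_jW(V_j).
\]

In both cases the family is finite if $\Sigma$ is a sphere or a torus.
\end{mainthm}

\begin{rem}
For the harmonic map heat flow, bubbling was first understood along times chosen to make the tension small \cite{St,Q,DT}. The passage to arbitrary times is due to Jendrej, Lawrie and Schlag \cite{JLS}, and Theorem~\ref{thm:1} is the counterpart of their result. In particular, the total energy of the bubbles does not depend on the sequence of times, although $\|\cT(f(t_k))\|_{L^2}$ is uncontrolled.
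\end{rem}

The phenomenon is not tied to a single trajectory.

\begin{mainthm}[Flows with small dissipation]\label{thm:2}
Let $f_k:\Sigma\times[-1,0]\to\R^n$ be smooth solutions of \eqref{eq:flow} with
\[
\sup_kE(f_k(-1))<\infty,\qquad \area(f_k(0))\le1,\qquad E(f_k(-1))-E(f_k(0))\to0 .
\]
Then a subsequence of $f_k(0)$ carries a family $(V_j)$ with $E(f_k(0))\to\sum_jE(V_j)$ and $W(f_k(0))\to\sum_jW(V_j)$. The family is finite if $\Sigma$ is a sphere or a torus.
\end{mainthm}

\begin{rem}
For sequences of Willmore surfaces, the energy identity was proved by Bernard and Rivi\`ere \cite{BR} when the conformal classes do not degenerate, and by Martino \cite{Ma} in $\R^3$ under an index bound. Laurain and Rivi\`ere \cite{LR} and Li, Yin and Zhou \cite{LYZ} relate the loss in a degenerating collar to a residue. The flow gives no control of the conformal class or the index, so we prove the elliptic tools that we need in Section~\ref{sec:prelim}.
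\end{rem}

\begin{rem}
We do not prove that the family is finite in genus at least two. Nor do we prove that the individual bubbles, or their locations, are independent of the sequence of times.
\end{rem}

\subsection{Summary of the proof}

Our starting point is the mechanism of \cite{JLS}. A structure of size $\rho$ has a lifetime, here at least of order $\rho^4$. Because the total dissipation is finite, this lifetime contains \emph{good times}, when the gradient is small at scale $\rho$ and elliptic bubbling applies. Quantization of the bubble energies then prevents a gradual loss of energy.

In \cite{JLS} this is implemented with a local energy inequality and the fact that harmonic spheres have energy in $4\pi\mathbb Z$. We have neither. The local energy flux of \eqref{eq:flow} contains $\nabla H$, which the energy does not control, and a very small bubble can be moved far at almost no cost in $L^2$. We therefore sort energy by the size of the curvature instead of by location, using
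\begin{equation}\label{eq:Theta}
\Theta_\rho(F):=\int\min(|A|,\rho^{-1})^2\,d\sigma .
\end{equation}
Bubbles much smaller than $\rho$ are invisible to $\Theta_\rho$, wherever they travel. We show that $\Theta_\rho$ is almost the same at all good times within a lifetime (Lemma~\ref{lem:compare}). In place of $4\pi\mathbb Z$ we use the set $\cS$ of finite sums of bubble energies, which we prove is countable (Proposition~\ref{prop:count}).

Averaging $E-\Theta_\rho$ over a time interval ending at $t_k$ gives a continuous function $h_k(\rho)$, the energy below scale $\rho$. It runs from $0$ to the full concentrated energy. At a scale where $f(t_k)$ has no bubble, $h_k$ is asymptotically in $\cS$. Across the scale of a bubble, it varies by at most the energy present at that scale. As $\cS$ has measure zero, the bubbles must account for the whole range of $h_k$.

\subsection{Notational conventions}

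We write $\mu_F=F_*\sigma$, $\omega_F=F_*(|A|^2\sigma)$ and $E(F;\Omega)=\omega_F(\Omega)$. The number $\Lambda\ge1$ bounds the energies and area ratios under consideration. Constants $C$ depend on $n$ and $\Lambda$, and on the limit surface when one is present. The symbols $\ll$ and $\simeq$ mean that a ratio tends to zero, or is bounded above and below. We fix a smooth function $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Subsequences are not relabeled.

\section{Preliminaries}\label{sec:prelim}

\subsection{Surfaces of bounded energy}

Simon's monotonicity formula \cite{Si2} bounds the area ratios of a closed surface by $CE(F)$, and gives
\begin{equation}\label{eq:mono}
\int\frac{|(F-x)^\perp|^2}{|F-x|^4}\,d\sigma\le C\qquad\text{for all }x\in\R^n .
\end{equation}
It also applies to bubbles, since the area bound lets the first variation formula extend across $Z$.

\begin{lem}[$\eps$-regularity {\cite[Proposition 2.6, Theorem 2.10]{KS1}}]\label{lem:eps}
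There is $\eps_0=\eps_0(n)>0$ such that, if $F$ is proper in a ball $B_r$ and $E(F;B_r)<\eps_0$, then
\[
r^2\sup_{F^{-1}B_{r/2}}|A|^2+\int_{F^{-1}B_{r/2}}\big(r^2|\nabla A|^2+r^4|\nabla^2A|^2\big)d\sigma\le C\big(E(F;B_r)+r^4\|\cT(F)\|_{L^2}^2\big).
\]
\end{lem}

When the right side is bounded, the surface in $B_{r/4}$ is covered by boundedly many graphs of size $\simeq r$, with $W^{4,2}$ bounds. If this holds near every point of an open set for a sequence $F_k$, a subsequence converges there to a proper immersion \cite{La,Br}. The local graphs converge weakly in $W^{4,2}$ and strongly in $C^2$; we call this \emph{$C^2$ convergence}. If $\|\cT(F_k)\|_{L^2}\to0$, the limit is a smooth Willmore immersion.

\begin{lem}[Weak limits {\cite[Theorem 1]{CL}, \cite[Theorem 3.1]{KL}}]\label{lem:weak}
Let $F_k$ be immersions of $\Sigma$ with bounded energy and area, and suppose $\mu_{F_k}\rightharpoonup\mu\ne0$. Then $\mu=\mu_G$ for a $W^{2,2}$ branched conformal immersion $G:M\to\R^n$ of a closed, possibly disconnected Riemann surface, with $E(G)<\infty$. In a holomorphic coordinate $z$ centered at any point, the induced metric is $|z|^{2m}e^{2w}|dz|^2$ with $w\in C^0\cap W^{1,2}$ and an integer $m\ge0$. At all but finitely many points $m=0$.
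\end{lem}

\begin{lem}[Lower semicontinuity \cite{Hu}]\label{lem:lsc}
Consider integral $2$-varifolds with locally bounded mass and generalized second fundamental forms bounded in $L^2$. If their weights converge, they converge as varifolds to a limit of the same kind. For open $\Omega$, the integrals over $\Omega$ of $|H|^2$, $|A^\circ|^2$ and $|A|^2$ are lower semicontinuous.
\end{lem}

Bubbles and the maps $G$ of Lemma~\ref{lem:weak} define such varifolds, and the generalized second fundamental form is the classical one. Indeed, they are covered up to null sets by $C^2$ graphs, and two such graphs have the same second fundamental form almost everywhere on their intersection. In particular their energies depend only on their area measures.

\begin{lem}[Superadditivity]\label{lem:super}
Suppose that closed surfaces $F_k$ of bounded energy converge, in finitely many pairwise orthogonal frames, to limits $V_j$ that are bubbles or maps as in Lemma~\ref{lem:weak}. Then $\liminf E(F_k)\ge\sum_jE(V_j)$. The same holds for $\int|H|^2$ and for $\int|A^\circ|^2$.
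\end{lem}

\begin{proof}
Pass to a subsequence along which all relative scales and positions converge, possibly to infinity. Let $Z_j$ consist of the finite limits of $(x_{i,k}-x_{j,k})/\lambda_{j,k}$ over those $i$ with $\lambda_{i,k}\ll\lambda_{j,k}$. Put $\Omega_j=B_R\setminus\bigcup_{z\in Z_j}\overline B_{1/R}(z)$. The sets $x_{j,k}+\lambda_{j,k}\Omega_j$ are disjoint for large $k$. Apply Lemma~\ref{lem:lsc} in each and let $R\to\infty$.
\end{proof}

Since $|A|^2=|A^\circ|^2+\frac12|H|^2$, an energy identity for $E$ therefore implies the one for $W$.

For an ambient vector field $Y$, the derivative of $|A|^2d\sigma$ along $F+\eps Y\circ F$ is $\st(Y)\,d\sigma$. In an orthonormal tangent frame,
\begin{equation}\label{eq:stress}
\st(Y)=2\la A_{ij},D^2Y(e_i,e_j)+DY\,A_{ij}\ra-4\la A_{il},A_{jl}\ra\la DYe_i,e_j\ra+|A|^2\la DYe_i,e_i\ra .
\end{equation}
This vanishes wherever $Y$ is a \emph{similarity field}, meaning a sum of a translation, a rotation and a dilation. On a closed surface, $\int\st(Y)\,d\sigma=2\int\la\cT,Y\ra\,d\sigma$. On a surface with finite energy and bounded area ratios, Cauchy--Schwarz gives
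\begin{equation}\label{eq:cut}
\begin{aligned}
&\int\st\big(\zeta(|x-z|/r)(Y-Y(z))\big)\,d\sigma\to0&&\text{as }r\to0,\\
&\int\st\big(\zeta(|x|/R)Y\big)\,d\sigma\to\int\st(Y)\,d\sigma&&\text{as }R\to\infty,\text{ for affine }Y.
\end{aligned}
\end{equation}
So it is enough to test the balancing condition with fields that are constant near each point of $Z$.

\subsection{Sequential bubbling}

Define the excess and the dilation flux about the origin by
\[
a_F(r):=\int_{r\le|F|<2r}\Big(|A|^2+\frac{|F^\perp|^2}{|F|^4}\Big)d\sigma,\qquad P_F(r):=\int\st\big(\zeta(|x|/r)\,x\big)\,d\sigma .
\]
Both depend only on the part of $F$ in $\{r\le|x|\le2r\}$. The obstruction to decay in a neck is the mode $y\log|y|$; compare \cite{LR,LYZ}. We remove it by a Pohozaev argument, as in \cite{DT}, applied to all sheets of an ambient annulus at once.

\begin{lem}[Decay in necks]\label{lem:neck}
Put $\gamma=1/\Lambda$. There are $\eps_1,C>0$ with the following property. Let $F$ be a proper immersion into $\{r_-<|x|<2r_+\}$, where $0<r_-<r_+<\infty$, with area ratios at most $\Lambda$ and $r_+^2\|\cT(F)\|_{L^2}\le1$. Suppose that $a_F(r)\le\eps_1$ and $|P_F(r)|\le(r/r_+)^2$ on $(r_-,r_+)$. Then on this interval
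\[
a_F(r)\le Cw(r),\qquad w(r):=(r_-/r)^\gamma+(r/r_+)^\gamma .
\]
\end{lem}

\begin{proof}
Otherwise there are $F_k$ with $a_{F_k}\le1/k$ and $\sup a_{F_k}/w_k\ge k$. Rescale so that at least half of this supremum is attained at $r=1$, and put $\eta_k^2=a_{F_k}(1)$. Then $\eta_k\to0$ and $w_k(1)=o(\eta_k^2)$. Hence $r_-\to0$, $r_+\to\infty$, and
\[
a_{F_k}(r)\le2\eta_k^2\max(r,r^{-1})^\gamma,\qquad \|\cT(F_k)\|_{L^2}+|P_{F_k}(1)|=o(\eta_k^2).
\]
By Lemma~\ref{lem:eps}, a subsequence converges in $C^2$ on $\R^n\setminus\{0\}$ to an immersion with $A=0$ and $F^\perp=0$. Its components are $m_i$-fold covers of punctured planes through the origin, with $\sum m_i\le\Lambda/\pi$.

Write the $i$-th sheet of $F_k$ as a graph $u_{i,k}(y)$ over the $m_i$-fold cover of a plane through the origin, parallel to one of its tangent planes on $\{|x|=1\}$. On compact sets, Lemma~\ref{lem:eps} gives $D^2u_{i,k}=O(\eta_k)$ in $W^{2,2}$, and so $Du_{i,k}=O(\eta_k)$. The bound on $F_k^\perp$ gives $u_{i,k}-y\cdot Du_{i,k}=O(\eta_k)$ in $L^2$. Thus $u_{i,k}/\eta_k\to v_i$ along a subsequence, weakly in $W^{4,2}_{\rm loc}$ and strongly in $C^2_{\rm loc}$. The operator $\cT$ linearizes to $\Delta^2$ at a plane, so $\Delta^2v_i=0$. Moreover,
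\[
\bar a(r):=\sum_i\int_{r<|y|<2r}\Big(|D^2v_i|^2+\frac{|v_i-y\cdot Dv_i|^2}{|y|^4}\Big)dy\le2\max(r,r^{-1})^\gamma,\qquad\bar a(1)=1 .
\]

Use polar coordinates $(r,\theta)$. The Fourier mode of $v_i$ with frequency $\nu\in m_i^{-1}\mathbb Z$ is a combination of powers $r^p$, $p\in\{\pm\nu,2\pm\nu\}$, with a factor $\log r$ allowed at repeated exponents. If $p\ne1$, then $2|p-1|\ge2/m_i>\gamma$, and the bound on $v_i-y\cdot Dv_i$ excludes this term. Hence $v_i=L_i'y+(\log r)L_iy$ with linear maps $L_i',L_i$.

Dividing \eqref{eq:stress} by $\eta_k^2$ and using $P_{F_k}(1)=o(\eta_k^2)$, we get
\[
0=\sum_i\int\Big(2\la D_{ab}v_i,v_i-y\cdot Dv_i\ra D_{ab}\zeta-4\la D_{ac}v_i,D_{bc}v_i\ra\,y_bD_a\zeta+|D^2v_i|^2\,y\cdot D\zeta\Big)dy,
\]
where $\zeta=\zeta(r)$. The linear parts $L_i'y$ do not contribute. For the scalar function $v=r\log r\cos\theta$ we have $v-y\cdot Dv=-r\cos\theta$, and in the polar frame
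\[
D^2v=\frac1r\begin{pmatrix}\cos\theta&-\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\]
The integrand is then $-2\cos^2\theta\,\Delta\zeta-4\zeta'/r+2\zeta'/r$, whose integral over the $m$-fold cover is $4\pi m$. Each component of $(\log r)L_iy$ is a multiple of a rotation of $v$. So $\sum_i4\pi m_i|L_i|^2=0$. All $v_i$ are thus linear, contradicting $\bar a(1)=1$.
\end{proof}

Let $\cS$ denote the set of finite sums of energies of bubbles, including $0$.

\begin{prop}[Compactness Lemma]\label{prop:compact}
Let $F_k$ be immersions of $\Sigma$ with bounded energy and $\|\cT(F_k)\|_{L^2}\to0$. Along a subsequence there is a bubble $(F,Z)$ such that $F_k\to F$ in $C^2$ on $\R^n\setminus Z$, and
\[
\mu_{F_k}\rightharpoonup\mu_F,\qquad\omega_{F_k}\rightharpoonup\omega_F+\sum_{z\in Z}m_z\delta_z,\qquad m_z\ge\eps_0,\quad m_z\in\cS .
\]
\end{prop}

\begin{proof}
Let $\omega$ be a weak limit of $\omega_{F_k}$ and let $Z$ be its set of atoms of mass at least $\eps_0$. Lemma~\ref{lem:eps} gives $C^2$ convergence off $Z$, and area does not concentrate at points. If $Y$ is constant near each point of $Z$, we may pass to the limit in $\int\st(Y)\,d\sigma=2\int\la\cT(F_k),Y\ra\,d\sigma$. So $(F,Z)$ is a bubble.

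We prove $m_z\in\cS$, for all such sequences, by induction on $\lfloor2m_z/\eps_0\rfloor$. Choose $r_0<1$ with $\omega(\overline B_{2r_0}(z))\le m_z+\eps_0/4$. Among the closed balls in $\overline B_{2r_0}(z)$ in which $F_k$ has energy at least $m_z-\eps_0/2$, let $\overline B_{\lambda_k}(x_k)$ have least radius. Then $\lambda_k\to0$, $x_k\to z$, and for large $k$
\begin{equation}\label{eq:small}
E\big(F_k;B_{r_0}(x_k)\setminus\overline B_{\lambda_k}(x_k)\big)\le\tfrac78\eps_0 .
\end{equation}
In the frame $(x_k,\lambda_k)$ we obtain a bubble $V_0$ and finitely many atoms. By minimality each atom has mass at most $m_z-\eps_0/2$, so it lies in $\cS$ by induction.

By \eqref{eq:mono}, the radii at which the excess about $x_k$ exceeds $\eps_1$ lie in boundedly many dyadic intervals. Along a subsequence there are thus scales $\lambda_k=\nu_k^0\ll\nu_k^1\ll\dots\ll\nu_k^p=r_0$ and $R_0>2$ such that no such radius lies in any interval $(R_0\nu_k^i,\nu_k^{i+1}/R_0)$. The flux about $x_k$ satisfies $|P(r)|\le Cr^2\|\cT(F_k)\|_{L^2}$, so Lemma~\ref{lem:neck} applies on these intervals. Summing over dyadic radii,
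\[
E\big(F_k;\{R\nu_k^i<|x-x_k|<\nu_k^{i+1}/R\}\big)\le CR_0^\gamma R^{-\gamma}\qquad(R\ge 2R_0).
\]
For $0<i<p$, the frame $(x_k,\nu_k^i)$ gives a bubble $V_i$, with no atom away from the origin by \eqref{eq:small}. Let $k\to\infty$ and then $R\to\infty$. We find that $m_z$ is the sum of $\sum_{0\le i<p}E(V_i)$ and the atoms in the frame $(x_k,\lambda_k)$.
\end{proof}

\subsection{The energies of bubbles}

Let $(F,Z)$ be a bubble. Its flux about any point vanishes, and its excess is summable over dyadic radii. Lemma~\ref{lem:neck}, with $r_-\to0$ or $r_+\to\infty$, gives $a(r)\lesssim r^\gamma$ about each point of $Z$ and $a_F(r)\lesssim r^{-\gamma}$ at infinity. Lemma~\ref{lem:eps} and elliptic regularity turn this into pointwise decay of the normal part of the position vector and of all $\nabla^jA$. The tangent planes therefore converge on each sheet, and $M$ has finitely many ends.

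Each end $\alpha$ tends to a point $z_\alpha\in Z$ or to infinity; in the latter case put $z_\alpha=0$. It is parametrized by $y$ in an $m_\alpha$-fold cover of $\{0<|y|<1\}$ or $\{|y|>1\}$, with $m_\alpha\le\Lambda/\pi$, so that
\begin{equation}\label{eq:end}
F=z_\alpha+L_\alpha y+|y|\,w .
\end{equation}
Here $L_\alpha$ is linear, injective and conformal. The function $w$ and all its derivatives in $(\log|y|,\arg y)$ are $O(e^{-\gamma\tau/2})$, where $\tau=|\log|y||$. We let $\chi_\alpha$ be a cutoff supported in the end and equal to $1$ for large $\tau$.

The next proof uses the finite-dimensional reduction familiar from \cite{Si1}.

\begin{prop}[Quantization]\label{prop:count}
The set $\cS$ is countable.
\end{prop}

\begin{proof}
It suffices to show that bubbles have countably many energies. We may fix an integer $\Lambda$, the surface $M$ with its end coordinates, and the data recording which ends tend to infinity and which share a point of $Z$. There are countably many such choices.

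Let $\varrho>0$ be a smooth function equal to $|y|$ on the ends, and extend $\tau$ smoothly. Give $M$ a metric equal to $|y|^{-2}|dy|^2$ on the ends. Let $H^s_\beta$ and $C^s_\beta$ consist of the $u$ with $e^{\beta\tau}u$ in $H^s$ and $C^s$. Fix $0<\beta<\beta'<\gamma/2$. By \eqref{eq:end}, each bubble has the form $\sum\chi_\alpha(z_\alpha+L_\alpha y)+\varrho w$ with $w\in C^8_{\gamma/2}$, and this space is separable in the norm of $C^7_{\beta'}$. If there were uncountably many energies, there would be bubbles $F$ and $G_i$ with $E(G_i)\ne E(F)$ such that the data $(z_\alpha,L_\alpha,w)$ of $G_i$ converge to those of $F$, with $w$ measured in $C^7_{\beta'}$.

Consider the maps
\[
F_{\xi,u}=F+\sum_\alpha\chi_\alpha\big(v_\alpha+K_\alpha(F-z_\alpha)\big)+\varrho u,\qquad\xi=(v_\alpha,K_\alpha)_\alpha .
\]
Here $K_\alpha$ is an $n\times n$ matrix, $v_\alpha\in\R^n$ depends only on the point of $Z$ to which $\alpha$ tends, and $v_\alpha=0$ for ends at infinity. The field $u\in H^6_\beta$ is normal to $F$. Choose $\xi_i\to0$ so that $F_{\xi_i,0}$ has the same $z_\alpha$ and $L_\alpha$ as $G_i$. Then $\varrho^{-1}(G_i-F_{\xi_i,0})\to0$ in $C^7_{\beta'}$. The implicit function theorem applies uniformly on unit balls of $M$ and reparametrizes $G_i$ as $F_{\xi_i,u_i}$, with $u_i\to0$ in $C^6_{\beta'}\subset H^6_\beta$.

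Let $\mathcal G(\xi,u)$ be the projection of $\varrho^3\cT(F_{\xi,u})$ to the normal bundle of $F$. On the ends it is a polynomial without constant term in $\varrho^{j-1}D_y^jF_{\xi,u}\in H^2_\beta$, $j=2,3,4$, with coefficients analytic in $D_yF_{\xi,u}$. As $H^2$ is an algebra, $\mathcal G$ is an analytic map into $H^2_\beta$ near $(0,0)$. Likewise $e(\xi,u):=E(F_{\xi,u})$ is analytic.

The operator $\partial_u\mathcal G(0,0)$ is elliptic. On each end it is asymptotic to the translation invariant operator $u\mapsto\varrho^3\Delta_y^2(\varrho u)$, whose indicial roots lie in $m_\alpha^{-1}\mathbb Z$. Such an operator is Fredholm $H^6_\beta\to H^2_\beta$ when the weight is not an indicial root \cite{LM}, and here $0<\beta<1/m_\alpha$. By Lyapunov--Schmidt reduction, all small zeros of $\mathcal G$ lie on a finite-dimensional analytic submanifold $\mathcal N$ through $(0,0)$.

Next, $de=0$ at $(\xi_i,u_i)$. A variation of $u$ or $K_\alpha$ is a field $\phi$ with $\varrho^{-1}|\phi|+|D_y\phi|+\varrho|D_y^2\phi|$ bounded on the ends. Split it with a cutoff near $\tau=N$. The compactly supported part contributes nothing, since $\cT=0$. The rest contributes $O(e^{-\gamma N/2})$ by \eqref{eq:end}, and we let $N\to\infty$. A variation of $v$ differs by a compactly supported field from an ambient field, so it contributes nothing by balancing.

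Thus $(\xi_i,u_i)\to(0,0)$ are critical points of the analytic function $e|_{\mathcal N}$. The {\L}ojasiewicz inequality $|e-e(0,0)|^\vartheta\le C|\nabla_{\mathcal N}e|$, valid near $(0,0)$ for some $\vartheta>0$ \cite{Lo}, gives $E(G_i)=E(F)$ for large $i$. This is a contradiction.
\end{proof}

\begin{lem}[Energy gap in low genus]\label{lem:gap}
If $\Sigma$ is a sphere or a torus, every non-flat limit $(F,Z)$ in Proposition~\ref{prop:compact} has energy at least $\eps_2(n,\Lambda)>0$.
\end{lem}

\begin{proof}
\emph{Step 1: each component $M'$ of $M$ is balanced.} For an end $\alpha$ tending to $Z$, define its force by $\Phi_\alpha\cdot v=\frac d{d\eps}|_{\eps=0}E(F+\eps\chi_\alpha v)$. Since $\cT(F)=0$, \eqref{eq:cut} gives
\begin{equation}\label{eq:force}
\int_{M'}\st(Y)\,d\sigma=\sum_{\alpha\subset M'}\Phi_\alpha\cdot Y(z_\alpha)
\end{equation}
for compactly supported $Y$ and for affine $Y$. The left side vanishes for similarity fields.

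For small fixed $\delta$ and large $k$, the preimage under $F_k$ of the spheres $\partial B_\delta(z)$, $z\in Z$, consists of one simple closed curve for each such end. Form the graph whose edges are these ends, and whose vertices are the components of $M$ and of the sets $F_k^{-1}(B_\delta(z))$. We may assume it is independent of $k$. The curves are disjoint in $\Sigma$, so the graph has at most $\operatorname{genus}(\Sigma)\le1$ independent cycles.

The forces sum to zero at every vertex. For a component of $M$ this is \eqref{eq:force}. For a component of $F_k^{-1}(B_\delta(z))$, translate that component with a cutoff near its boundary and use $\|\cT(F_k)\|_{L^2}\to0$. Hence the nonzero forces lie on a simple cycle, and $M'$ has either none or exactly two, $\Phi$ at $z_1$ and $-\Phi$ at $z_2$. In the second case, \eqref{eq:force} for the dilation and the rotations about $z_1$ shows that $z_2-z_1$ is both orthogonal and parallel to $\Phi$. So $z_1=z_2$. In either case the right side of \eqref{eq:force} vanishes for all $Y$.

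\emph{Step 2: a connected bubble with $\#Z\le\Lambda/\eps_0$ and small energy $\eta$ is flat.} Adding a point if necessary, assume $Z\neq\emptyset$. For $z\in Z$, call $r\in2^{\mathbb Z}$ exceptional if $\{r/4<|x-z|<8r\}$ meets $Z$ or contains a dyadic annulus about $z$ with excess greater than $\eps_1$. There are at most $C$ exceptional radii. By Lemma~\ref{lem:neck} the excess at radius $r$ is at most $C2^{-\gamma i}$, where $i=i(z,r)$ is the dyadic distance to the nearest exceptional radius.

Suppose $z$ is a point of $Z$ nearest to $x$ and $r\le|x-z|<2r$. Then $B_{r/2}(x)$ misses $Z$ and has energy at most $C\min(\eta,2^{-\gamma i})$. By Lemma~\ref{lem:eps}, the preimage of all such $x$ is covered by $C$ open graphs, on each of which the tangent plane oscillates by at most $C\eta^{1/4}2^{-\gamma i/4}$. The sum of these oscillations over all $z$ and $r$ is at most $C\eta^{1/4}$. By connectedness, all tangent planes are within $C\eta^{1/4}$ of one plane $\Pi$.

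Let $Y$ be the orthogonal projection onto $\Pi^\perp$. For small $\eta$, \eqref{eq:stress} gives $\st(Y)\ge|A|^2$. But $\int\st(Y)\,d\sigma=0$ by balancing and \eqref{eq:cut}. So $A=0$.
\end{proof}

\subsection{Properties of the flow}

The first lemma replaces the local energy inequality. A transport mechanism for area measures is also used, for the M\"obius-invariant flow, in \cite{AJ}.

\begin{lem}[Transport of area]\label{lem:transport}
Let $f$ solve \eqref{eq:flow} on an interval $I$, with energy at most $\Lambda$, and let $D=\int_I\|\cT(f(t))\|_{L^2}\,dt<\infty$. There is a measure $m$ on $\Sigma$ such that, for $t,t'\in I$,
\[
m\le\sigma_t,\qquad(\sigma_t-m)(\Sigma)\le CD,\qquad\int|f(t)-f(t')|^2\,dm\le D^2 .
\]
Consequently, for $\varphi\in C^1_c(\R^n)$, $x_0\in\R^n$ and $\rho>0$,
\begin{equation}\label{eq:weakstab}
\rho^{-2}\Big|\int\varphi\Big(\frac{x-x_0}\rho\Big)\,d(\mu_{f(t)}-\mu_{f(t')})\Big|\le C_\varphi D\rho^{-2}.
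\end{equation}
\end{lem}

\begin{proof}
Let $m$ be the pointwise infimum of the area densities $\sigma_t$, $t\in I$. Since $\partial_t\sigma_t=\la H,\cT\ra\sigma_t$, the mass of $\sigma_t-m$ is at most $\int_I\int|H||\cT|\,d\sigma\,dt\le CD$. Minkowski's inequality and $m\le\sigma_t$ give the third bound. For \eqref{eq:weakstab}, replace both area measures by $m$. Then apply Cauchy--Schwarz on the set where $f(t)$ or $f(t')$ lies in the support of the test function, which has measure $O(\rho^2)$.
\end{proof}

Closeness in this sense controls the truncated energy \eqref{eq:Theta}. Distinct sheets may almost coincide while having different curvatures, so the comparison is made sheet by sheet.

\begin{lem}[Comparison of truncated energies]\label{lem:compare}
Let $F_k$ be immersions of $\Sigma$ with bounded energy and $\rho_k^2\|\cT(F_k)\|_{L^2}\to0$. Let $G_k:M\to\R^n$ be either
\begin{enumerate}
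\item[(a)] a second sequence with these properties, or
\item[(b)] a fixed map as in Lemma~\ref{lem:weak}, in which case assume $\rho_k\to0$.
\end{enumerate}
Suppose $\pi_k$ are measures on $\Sigma\times M$ with marginals at most $\sigma_{F_k}$ and $\sigma_{G_k}$, and
\[
\sigma_{F_k}(\Sigma)-\pi_k(\Sigma\times M)=o(\rho_k^2),\qquad\int|F_k(p)-G_k(p')|^2\,d\pi_k(p,p')=o(\rho_k^4).
\]
Then $\limsup_k\big(\Theta_{\rho_k}(F_k)-\Theta_{\rho_k}(G_k)\big)\le0$.
\end{lem}

\begin{proof}
We drop the index $k$. Fix a small $\delta>0$ and put $r=\delta^2\rho$. Write $o_\delta$ for a quantity whose upper limit in $k$ tends to $0$ with $\delta$. Constants are independent of $k$ and $\delta$.

\emph{Step 1: patches.} We construct finitely many copies $Q$ of the square $[-r/2,r/2]^2$, injective maps $\phi_Q:Q\to M$, and $\R^n$-valued quadratic polynomials $q_Q$ with the following properties. Here $c_Q$ is the norm of the second fundamental form of $q_Q$ at $0$.
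\begin{enumerate}
\item[(P1)] The sets $\phi_Q(Q)$ overlap at most $C$ times and cover $M$ up to area $o_\delta\rho^2$. Each $G\circ\phi_Q$ is $C$-Lipschitz, with area element in $[C^{-1},C]$.
\item[(P2)] $|G\circ\phi_Q-q_Q|\le Cr$, $r|D^2q_Q|\le C$, and $Dq_Q(0)$ has singular values in $[C^{-1},C]$.
\item[(P3)] $\sum_Q\int_Q\big(r^{-4}|G\circ\phi_Q-q_Q|^2+\big||A|\circ\phi_Q-c_Q\big|^2\big)dy=o_\delta$.
\end{enumerate}
We define $q_Q$ by requiring that $G\circ\phi_Q-q_Q$ and its derivatives of orders one and two have mean zero on $Q$. By Poincar\'e's inequality, the first term of (P3) is controlled by $\sum_Q\|D^2(G\circ\phi_Q-q_Q)\|_{L^2(Q)}^2$.

In case (a), let $\ell=\delta\rho$. The points $x$ with $E(G;B_\ell(x))\ge\eps_0$ lie in $C$ balls of radius $2\ell$, whose preimage has area at most $C\delta^2\rho^2$. On the $\ell/4$-neighborhood of the remaining points, Lemma~\ref{lem:eps} and a covering argument give $|A|\le C/\ell$ and $\int(|\nabla A|^2+|A|^4)\le C\ell^{-2}$. Choose a maximal intrinsically $r/4$-separated set in the preimage of these remaining points. Around each of its points, write the surface as a graph $(y,u_Q(y))$ over a square $Q$ in the tangent plane. Then
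\[
|Du_Q|+r|D^2u_Q|\le C\delta,\qquad\sum_Q\int_Q|D^3u_Q|^2\le C\ell^{-2}.
\]
This gives (P1) and (P2), and Poincar\'e's inequality gives (P3) with bound $C\delta^2$. Here $q_Q(y)=(y,p_Q(y))$, with $|Dp_Q(0)|+r|D^2p_Q|\le C\delta$.

In case (b), cover $M$ minus its branch points by finitely many charts. Use coordinate discs and, near a branch point, overlapping sectors in the coordinate $z^{m+1}$. In each chart $G$ is conformal, with conformal factor bounded above and below, and $|D^2G|\le C(|A|+|Dw|)\in L^2$. Take all squares of a grid of side $r$ that lie in a chart. They cover everything but a set of area $O(r^2)$ around the branch points, which gives (P1). As $r\to0$ we have $\sup_Q\|D^2G\|_{L^2(Q)}\to0$. So $Dq_Q(0)$, the mean of $DG$, is uniformly close to a conformal matrix with controlled factor, and (P2) follows. The piecewise means of $DG$ and $D^2G$ converge to these functions in $L^2$. Since $|A|$ is a continuous function of $(DG,D^2G)$ bounded by $C|D^2G|$, (P3) follows.

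\emph{Step 2: pairing.} Denote by $Q$ the patches of $F$, constructed as in case (a), and by $Q'$ those of $G$. For each surface, pass to disjoint Borel subsets of the patches with the same union. Restrict $\pi$ to $\{|F(p)-G(p')|\le r\}$, and let $\pi_{QQ'}$ be its part in the product of two such subsets. The first marginal of $\sum\pi_{QQ'}$ misses a mass $o_\delta\rho^2$ of $\sigma_F$, which contributes $o_\delta$ to $\Theta_\rho(F)$. By (P1) and the area ratio bound, each patch is paired nontrivially with at most $C$ others.

Fix $\theta>0$, and call a pair \emph{heavy} if $\pi_{QQ'}$ has mass at least $\theta r^2$. By (P3), $\sum_Qr^2c_Q^2\le C$. So the other pairs contribute at most $C\theta+o_\delta$ to $\Theta_\rho(F)$.

\emph{Step 3: heavy pairs.} Use coordinates $x=(x',x'')$ in which the patch $Q$ is the graph of $u_Q$. Put $\Psi(x)=x''-p_Q(x')$ and $\psi=\Psi\circ q_{Q'}$, a polynomial of degree at most four. Within distance $Cr$ of the patch, $D\Psi$ differs by $O(\delta)$ from the projection $x\mapsto x''$. So on the support of $\pi_{QQ'}$, in patch coordinates $(y,y')$,
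\[
|\psi(y')|\le|u_Q-p_Q|(y)+C|F(p)-G(p')|+C|G\circ\phi_{Q'}-q_{Q'}|(y').
\]
By (P3) and the hypothesis, $r^{-4}\sum\int|\psi|^2d\pi_{QQ'}=o_\delta$.

For a heavy pair, the $y'$-marginal of $\pi_{QQ'}$ has density at most $C$ and mass at least $\theta r^2$. After rescaling to the unit square, such densities form a weakly compact set, and each defines a norm on polynomials of degree at most four. Hence $\epsilon_{QQ'}:=r^{-1}|D\psi(0)|+|D^2\psi(0)|$ satisfies
\begin{equation}\label{eq:remez}
\sum_{\rm heavy}r^2\epsilon_{QQ'}^2\le C_\theta r^{-4}\sum\int|\psi|^2d\pi_{QQ'}=C_\theta o_\delta .
\end{equation}
In particular $|D\psi(0)|\le C_\theta o_\delta$, uniformly over heavy pairs.

Choose $a_1,a_2\in\R^2$ so that $e_i=Dq_{Q'}(0)a_i$ are orthonormal, and put $N=D\Psi(q_{Q'}(0))$. Then $Ne_i=D\psi(0)a_i$ is small, so the components $e_i'$ are orthonormal up to an error $C_\theta o_\delta$. The chain rule gives
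\[
D^2p_Q(e_i',e_j')=N\,D^2q_{Q'}(a_i,a_j)-D^2\psi(0)(a_i,a_j).
\]
The normal part of $D^2q_{Q'}(a_i,a_j)$ is the second fundamental form of $q_{Q'}$ at $0$. The map $N$ sends the tangential part to a vector of length at most $C|D\psi(0)||D^2q_{Q'}|\le C\epsilon_{QQ'}$. Therefore
\begin{equation}\label{eq:cQ}
c_Q\le|D^2p_Q|\le(1+C_\theta o_\delta)\,c_{Q'}+C\epsilon_{QQ'} .
\end{equation}

\emph{Step 4: conclusion.} The function $c\mapsto\min(c,\rho^{-1})$ is increasing, concave and $1$-Lipschitz, and vanishes at $0$. Apply it to \eqref{eq:cQ} and take norms in $L^2(\sum_{\rm heavy}\pi_{QQ'})$. By (P3) and \eqref{eq:remez}, the heavy pairs contribute at most $\Theta_\rho(G)+C_\theta o_\delta$ to $\Theta_\rho(F)$. Thus $\Theta_\rho(F)\le\Theta_\rho(G)+C\theta+C_\theta o_\delta$. Let $k\to\infty$, then $\delta\to0$, then $\theta\to0$.
\end{proof}

\section{Proofs of the main results}

\subsection{Good times}\label{ssec:good}

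Let $f_k$ be solutions of \eqref{eq:flow} on $[-1,0]$ with bounded energy and
\[
E(f_k(-1))-E(f_k(0))\le d_k,\qquad0<d_k\to0 .
\]
For now we assume nothing about their areas. In this subsection and the next, all sequences of scales are bounded above.

We call $s_k\in[-1,0]$ \emph{good for $\rho_k$} if $s_k=O(\rho_k^4)$ and $\rho_k^2\|\cT(f_k(s_k))\|_{L^2}\to0$. This notion is unchanged when $\rho_k$ is multiplied by a constant. Put $I_k(\rho)=[-d_k^{1/2}\rho^4,0]$. By \eqref{eq:diss},
\begin{equation}\label{eq:cheb}
\big|\{s\in I_k(\rho):\rho^4\|\cT(f_k(s))\|_{L^2}^2>d_k^{1/4}\}\big|\le d_k^{1/4}|I_k(\rho)| ,
\end{equation}
so good times exist at every scale. Define the \emph{energy below scale $\rho$} by
\[
h_k(\rho):=E(f_k(0))-\frac1{|I_k(\rho)|}\int_{I_k(\rho)}\Theta_\rho(f_k(s))\,ds .
\]
Since $f_k$ is smooth, $h_k(\rho)\to0$ as $\rho\to0$. For $\rho\le\rho'\le2\rho$ we have $\Theta_{\rho'}\le\Theta_\rho\le(\rho'/\rho)^2\Theta_{\rho'}$, and hence
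\begin{equation}\label{eq:lip}
|h_k(\rho')-h_k(\rho)|\le C(\rho'/\rho-1).
\end{equation}

\begin{lem}[Lifetime of a scale]\label{lem:life}
Let $s_k$ be good for $\rho_k$.
\begin{enumerate}
\item In any frame $(x_k,\rho_k)$, the surfaces $f_k(0)$ and $f_k(s_k)$ have the same subsequential varifold limits, and these are bubbles.
\item For every $\kappa>0$,
\[
h_k(\kappa\rho_k)=\int\big(|A|^2-(\kappa\rho_k)^{-2}\big)_+\,d\sigma_{f_k(s_k)}+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
On a time interval of length $O(\rho_k^4)$, \eqref{eq:diss} and Cauchy--Schwarz give $D=o(\rho_k^2)$ in Lemma~\ref{lem:transport}. Part (1) follows from \eqref{eq:weakstab}, Proposition~\ref{prop:compact} and Lemma~\ref{lem:lsc}.

For (2), let $s_k'\in I_k(\kappa\rho_k)$ be any times outside the exceptional set in \eqref{eq:cheb}. Apply Lemma~\ref{lem:compare}(a) in both directions, taking for $\pi_k$ the measure $m$ of Lemma~\ref{lem:transport} placed on the diagonal. This gives $\Theta_{\kappa\rho_k}(f_k(s_k'))-\Theta_{\kappa\rho_k}(f_k(s_k))\to0$. The convergence is uniform in $s_k'$, because the choice was arbitrary. The exceptional set contributes $o(1)$ to the average, and $E(f_k(s_k))-E(f_k(0))\to0$.
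\end{proof}

We now extract a \emph{maximal family} carried by $f_k(0)$. Suppose $V_1,\dots,V_{j-1}$ have been chosen. Let $e_j$ be the supremum of the energies of the subsequential limits of $f_k(0)$ in frames orthogonal to the previous ones. If $e_j=0$, stop. Otherwise pass to a subsequence with such a limit $V_j$ of energy at least $e_j/2$. If the process does not stop, then $e_j\to0$ by Lemma~\ref{lem:super}, and we take a diagonal subsequence. We obtain a family $(V_j)_{j\in J}$ with the following property:
\begin{equation}\label{eq:max}
\text{every subsequential limit in a frame orthogonal to all }(x_{j,k},\lambda_{j,k})\text{ is flat.}
\end{equation}
We may assume that all ratios $\lambda_{i,k}/\lambda_{j,k}$ converge in $[0,\infty]$. If $\Sigma$ is a sphere or a torus, then $J$ is finite by Lemmas~\ref{lem:life}(1), \ref{lem:gap} and~\ref{lem:super}.

\subsection{Quantization of the energy below a scale}

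\begin{lem}\label{lem:value}
Let $\rho_k$ be a sequence of scales, defined along any subsequence. There are a further subsequence and $b\in\cS$ such that, for all $\kappa>0$,
\[
b\le\liminf_kh_k(\kappa\rho_k)\le\limsup_kh_k(\kappa\rho_k)\le b+\sum_{j:\ \lambda_{j,k}\simeq\rho_k}E(V_j).
\]
\end{lem}

\begin{proof}
We may assume that each ratio $\lambda_{j,k}/\rho_k$ converges in $[0,\infty]$. Let $s_k$ be good for $\rho_k$, and put $F_k=\rho_k^{-1}f_k(s_k)$, so that $\|\cT(F_k)\|_{L^2}\to0$.

We choose mutually diverging sequences of centers $y_{i,k}$. Begin with the points $x_{j,k}/\rho_k$ for which $\lambda_{j,k}\simeq\rho_k$. Then, as long as this is possible along a subsequence, add a sequence that diverges from all the previous ones and around which the limit of $\omega_{F_k}$ has an atom. At most $\Lambda/\eps_0$ sequences are added. By a diagonal argument, Proposition~\ref{prop:compact} applies to every $F_k-y_{i,k}$; call the limit $U_i$. There are finitely many atoms in all, and their total mass $b$ belongs to $\cS$. By Lemma~\ref{lem:life}(1) and \eqref{eq:max}, $U_i$ is flat for the added centers. For the other centers it has the energy of the corresponding $V_j$.

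Fix $\kappa$. We claim that there is $N$ such that, for $k\ge N$, the curvature of $F_k$ is less than $1/\kappa$ outside $\bigcup_{i\le N}B_N(y_{i,k})$. If not, along a subsequence there are points $y_k$, diverging from every $y_{i,k}$, at which $|A|\ge1/\kappa$ on some sheet. A subsequential limit of $F_k-y_k$ is flat by \eqref{eq:max}, and has no atoms by the choice of centers. The convergence is then in $C^2$, a contradiction.

The claim gives
\[
\limsup_k\int(|A|^2-\kappa^{-2})_+\,d\sigma_{F_k}\le b+\sum_iE(U_i).
\]
The lower limit is at least $b$, since the balls of radius $\delta$ around the atoms have area $O(\delta^2)$. Now apply Lemma~\ref{lem:life}(2).
\end{proof}

\begin{prop}\label{prop:main}
For every $R>0$ we have $\limsup_kh_k(R)\le\sum_jE(V_j)$.
\end{prop}

\begin{proof}
Pass to a subsequence along which $h_k(R)$ tends to its upper limit $B$. Partition $J$ into classes $c$ of comparable scales. For each class, choose a representative scale $\lambda_{c,k}$ and put $E_c=\sum_{j\in c}E(V_j)$. By Lemma~\ref{lem:value} and a diagonal argument, we may assume that there are numbers $b_c$ such that all limit points of $h_k(\kappa\lambda_{c,k})$, for all $\kappa>0$, lie in $[b_c,b_c+E_c]$.

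Let $0<e<B$. By continuity, for large $k$ there is $\rho_k\in(0,R)$ with $h_k(\rho_k)=e$.

\textbf{Case 1:} For some class $c$, we have $\rho_k/\lambda_{c,k}\to\kappa\in(0,\infty)$ along a subsequence. Then $e\in[b_c,b_c+E_c]$ by \eqref{eq:lip}.

\textbf{Case 2:} There is no such class. Then the sum in Lemma~\ref{lem:value}, applied to $\rho_k$, is empty. Hence $e\in\cS$.

We have shown that
\[
(0,B)\subset\cS\cup\bigcup_c\,[b_c,b_c+E_c].
\]
By Proposition~\ref{prop:count}, $\cS$ has Lebesgue measure zero. So $B\le\sum_cE_c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Assume that $E(f_k(0))$ converges, and take the maximal family of Section~\ref{ssec:good}. By Lemma~\ref{lem:transport}, $\area(f_k(s))\le2$ on $[-1,0]$ for large $k$. Hence $\Theta_R(f_k(s))\le2R^{-2}$, and Proposition~\ref{prop:main} gives
\[
\sum_jE(V_j)\ge\lim_kE(f_k(0))-2R^{-2}.
\]
Let $R\to\infty$. Lemma~\ref{lem:super} gives the reverse inequality and then the identity for $W$. Finiteness for spheres and tori was shown in Section~\ref{ssec:good}. \qed

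\subsection{Proof of Theorem \ref{thm:1}}

Let $E_+=\lim_{t\to T_+}E(f(t))$. Put $\ell_k=(T_+-t_k)^{1/4}$ if $T_+<\infty$, and $\ell_k=(t_k/2)^{1/4}$ otherwise. For large $k$, the flows
\[
f_k(s):=\ell_k^{-1}f(t_k+\ell_k^4s),\qquad s\in[-1,0],
\]
are defined, and their dissipation tends to zero.

\emph{Global solution.} By Lemma~\ref{lem:transport} and \eqref{eq:diss}, for $t>t_0$,
\[
\area(f(t))\le\area(f(t_0))+C(t-t_0)^{1/2}\big(E(f(t_0))-E_+\big)^{1/2}.
\]
Thus $\area(f(t))=o(t^{1/2})$, so $\area(f_k(0))\to0$ and Theorem~\ref{thm:2} applies. A non-empty limit at scale $\lambda_{j,k}$ requires area $\gtrsim\lambda_{j,k}^2$. In the original variables this gives $\lambda_{j,k}\ll\ell_k$.

\emph{Finite time blow-up.} We have
\begin{equation}\label{eq:tail}
\int_t^{T_+}\|\cT(f(s))\|_{L^2}\,ds=o\big((T_+-t)^{1/2}\big).
\end{equation}
By Lemma~\ref{lem:transport}, the areas are bounded and $\mu_{f(t)}$ converges to a measure $\mu_*$. By Lemma~\ref{lem:weak}, $\mu_*=\mu_{f_*}$ for some $f_*:M\to\R^n$, with $M$ empty if $\mu_*=0$.

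Take the maximal family for $f_k(0)$ and express its frames in the original variables, so that $\lambda_{j,k}=O(\ell_k)$. Suppose $\lambda_{j,k}\simeq\ell_k$ along a subsequence. By \eqref{eq:weakstab} and \eqref{eq:tail}, $V_j$ is then also the limit of $f_*$ in the same frame. The energy of $f_*$ in balls of radius $O(\ell_k)$ tends to zero, so $V_j$ is flat by Lemma~\ref{lem:lsc}, a contradiction. Hence $\lambda_{j,k}\ll\ell_k$. Lemma~\ref{lem:super}, with the additional frame $(0,1)$, gives
\begin{equation}\label{eq:upper}
E(f_*)+\sum_jE(V_j)\le E_+ .
\end{equation}

For the reverse inequality, let $s_k$ be good for the scale $1$, and put $t_k'=t_k+\ell_k^4s_k$. Then $\ell_k^2\|\cT(f(t_k'))\|_{L^2}\to0$. Let $m_k$ be the measure of Lemma~\ref{lem:transport} on $[t_k',T_+)$, where $D=o(\ell_k^2)$ by \eqref{eq:tail}. As $t\to T_+$, the maps $f(t)$ converge in $L^2(m_k)$ to a map $g_k$ with
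\[
(g_k)_*m_k\le\mu_*,\qquad\int|f(t_k')-g_k|^2\,dm_k=o(\ell_k^4),\qquad(\sigma_{t_k'}-m_k)(\Sigma)=o(\ell_k^2).
\]
If $\mu_*=0$, then $m_k=0$, so $\area(f(t_k'))=o(\ell_k^2)$ and $\Theta_{\ell_k}(f(t_k'))\to0$. Otherwise, disintegrate $\sigma_{f_*}=\int\sigma^x\,d\mu_*(x)$ over the fibers of $f_*$, and set
\[
\pi_k=\int\delta_p\otimes\sigma^{g_k(p)}\,dm_k(p).
\]
These measures satisfy the hypotheses of Lemma~\ref{lem:compare}(b) with $\rho_k=\ell_k$. In both cases,
\[
\limsup_k\Theta_{\ell_k}(f(t_k'))\le E(f_*).
\]
By Lemma~\ref{lem:life}(2), $\liminf_kh_k(1)\ge E_+-E(f_*)$. Proposition~\ref{prop:main} now gives equality in \eqref{eq:upper}, and the identity for $W$ follows from Lemma~\ref{lem:super}. Finiteness for spheres and tori again comes from Section~\ref{ssec:good}. \qed

\begin{thebibliography}{99}
\bibitem{AJ} M. Ahmedou and R. Jakob, \emph{Uniqueness of finite-time varifold limits for the M\"obius-invariant Willmore flow}, arXiv:2609.00501.
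\bibitem{BR} Y. Bernard and T. Rivi\`ere, \emph{Energy quantization for Willmore surfaces and applications}, Ann. of Math. 180 (2014).
\bibitem{Bl} S. Blatt, \emph{A singular example for the Willmore flow}, Analysis 29 (2009).
\bibitem{BS} S. Blatt and M. Schlierf, \emph{A new localization approach for Willmore flows: asymptotic analysis for the Dirichlet problem}, arXiv:2610.26602.
\bibitem{Br} P. Breuning, \emph{Immersions with bounded second fundamental form}, J. Geom. Anal. 25 (2015).
\bibitem{CL} J. Chen and Y. Li, \emph{Bubble tree of branched conformal mappings and applications to the Willmore functional}, Amer. J. Math. 136 (2014); arXiv:1112.1818.
\bibitem{CFS} R. Chill, E. Fa\v sangov\'a and R. Sch\"atzle, \emph{Willmore blowups are never compact}, Duke Math. J. 147 (2009).
\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995).
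\bibitem{Hu} J. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986).
\bibitem{JLS} J. Jendrej, A. Lawrie and W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow}, Forum Math. Pi 13 (2025).
\bibitem{KL} E. Kuwert and Y. Li, \emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$}, Comm. Anal. Geom. 20 (2012).
\bibitem{KS1} E. Kuwert and R. Sch\"atzle, \emph{The Willmore flow with small initial energy}, J. Differential Geom. 57 (2001).
\bibitem{KS2} E. Kuwert and R. Sch\"atzle, \emph{Gradient flow for the Willmore functional}, Comm. Anal. Geom. 10 (2002).
\bibitem{KS3} E. Kuwert and R. Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. 160 (2004).
\bibitem{LN} T. Lamm and H. T. Nguyen, \emph{Branched Willmore spheres}, J. Reine Angew. Math. 701 (2015).
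\bibitem{LMR} T. Lan, D. Martino and T. Rivi\`ere, \emph{The analysis of Willmore surfaces and its generalizations in higher dimensions}, arXiv:2511.01777.
\bibitem{La} J. Langer, \emph{A compactness theorem for surfaces with $L_p$-bounded second fundamental form}, Math. Ann. 270 (1985).
\bibitem{LR} P. Laurain and T. Rivi\`ere, \emph{Energy quantization of Willmore surfaces at the boundary of the moduli space}, Duke Math. J. 167 (2018).
\bibitem{LYZ} Y. Li, H. Yin and J. Zhou, \emph{3-circle theorem for Willmore surfaces II: degeneration of the complex structure}, arXiv:2411.06453.
\bibitem{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{Lo} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IHES notes (1965).
\bibitem{Ma} D. Martino, \emph{Energy quantization for Willmore surfaces with bounded index}, arXiv:2305.08668.
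\bibitem{PR} F. Palmurella and T. Rivi\`ere, \emph{The parametric approach to the Willmore flow}, Adv. Math. 400 (2022).
\bibitem{Q} J. Qing, \emph{On singularities of the heat flow for harmonic maps from surfaces into spheres}, Comm. Anal. Geom. 3 (1995).
\bibitem{Si1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Si2} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993).
\bibitem{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).
\end{thebibliography}

\end{document}
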